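\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}

\title[Extremal polynomials on systems of arcs and curves]
{Chebyshev and $L^p$ extremal polynomials on systems of arcs and curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $0<p\le\infty$, we find the asymptotics of the least $L^p$ norm of a monic
polynomial on a finite system of arcs and curves in arbitrary position. No
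smoothness is assumed; finite length is enough. For $p>1$ we also obtain
Szeg\H{o}--Widom asymptotics of the extremal polynomials. We compare these
polynomials with an oscillating two-term ansatz and show that the first
variation at the ansatz vanishes in the limit, so that only a convex remainder
is left. The case $p=\infty$ solves the problem on Chebyshev polynomials of
systems containing arcs that Widom left open in 1969. The factor $2$ that he
conjectured is replaced by the Legendre transform of an entropy.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $K$ be the union of disjoint plane continua $K_1,\ldots,K_N$, none of them a
point, such that $\Omega\coloneqq\widehat{\mathbb C}\setminus K$ is connected,
and let $\omega$ be the equilibrium measure of $K$. As in \cite{Widom}, we let
$P_n$ be a solution to the extremal problem
\begin{equation}\label{eq:problem}
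 W_n\coloneqq(\capa K)^{-n}\min\big\{\norm{P}:\ P(z)=z^n+\cdots\big\},\qquad
 \norm{P}\coloneqq\begin{cases}\big(\int|P|^p\dd\sigma\big)^{1/p},&0<p<\infty,\\
 \sup_K\rho|P|,&p=\infty.\end{cases}
\end{equation}
For $p<\infty$, $\sigma=\rho^p\omega+\sigma_s$ is a finite positive measure on
$K$ with $\sigma_s\perp\omega$. For $p=\infty$, the weight
$\rho\colon K\to[0,\infty)$ is upper semicontinuous. We always assume the
Szeg\H{o} condition $\int\log\rho\dd\omega>-\infty$. When $p=\infty$ and
$\rho=1$, $P_n$ is the Chebyshev polynomial of $K$.

Widom \cite{Widom} determined the asymptotics of $W_n$ for $p=2$ on every system
of smooth arcs and curves. For $p=\infty$ he did so for systems of closed curves
and for systems of real intervals, and he conjectured that the presence of an arc
always doubles the expression that is valid for closed curves. The conjecture is
false \cite{TD,TY}, and the problem of finding the right formula has remained
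open; see \cite[Section 3]{CSZreview}. Our main result gives this formula for
every $p$.

To state it, we let $\psi$ be a conformal map onto $\Omega$, with
$\psi(\infty)=\infty$, from a domain $D$ bounded by disjoint circles
$T_1,\ldots,T_N$, where $T_j$ corresponds to $K_j$. We put $T\coloneqq\partial D$
and use $\psi$ to identify functions on $\Omega$ with functions on $D$. Our only
geometric assumption is that
\begin{equation}\label{eq:hyp}
 \psi'\text{ has a finite nonzero nontangential limit almost everywhere on }T.
\end{equation}
This holds whenever $\partial K$ has finite length, because the derivative of the
exterior Riemann map of each $K_j$ is then in $H^1$
\cite[Theorems 6.8 and 10.11]{Pommerenke}. Thus each $K_j$ may be a rectifiable
arc, a region bounded by a rectifiable curve, a tree, or a combination of these.

The harmonic measure $m$ of $D$ at $\infty$ is carried to $\omega$ by the boundary
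values of $\psi$. After a null set has been removed from $T$, almost every point
$z$ of $K$ has either one preimage $w_+(z)$ or two preimages $w_\pm(z)$, one for
each side of $K$ (see Lemma~\ref{lem:sides}). For a function $F$ on $T$, we write
$F_\pm\coloneqq F\circ w_\pm$, with $F_-\coloneqq0$ at one-sided points. We set
\begin{equation}\label{eq:norm}
 \norm{F}_p\coloneqq\Big(\int_K\int_0^{2\pi}\rho^p\,|F_++e^{i\vartheta}F_-|^p\,
 \frac{\mathrm d\vartheta}{2\pi}\dd\omega\Big)^{1/p},\qquad
 \norm{F}_\infty\coloneqq\operatorname*{ess\,sup}_\omega\rho\,(|F_+|+|F_-|).
\end{equation}
A \emph{character} is an element $\chi$ of $(\R/\Z)^N$ with $\sum\chi_j=0$. We let
$\mathcal N(\chi)$ be the Smirnov class of multivalued analytic functions in $D$
that acquire the factor $e^{2\pi i\chi_j}$ on a counterclockwise circuit of $T_j$.
Branches are fixed once and for all by cutting $D$ into a simply connected domain
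containing $\infty$. Define
\begin{equation}\label{eq:mu}
 \mu_p(\chi)\coloneqq\inf\big\{\norm F_p:\ F\in\mathcal N(\chi),\ F(\infty)=1\big\}.
\end{equation}
Finally, let $g$ be the Green function of $\Omega$ with pole at $\infty$, and let
$\Phi\coloneqq e^{g+i\tilde g}$, with $\Phi(z)\sim z/\capa K$. Then
$P_n\Phi^{-n}$ has character $\chi_n\coloneqq(-n\,\omega(K_j))_{j=1}^N$. We denote
the closure of $\{\chi_n:n\ge1\}$ by $\mathcal G$, and we put
\begin{equation}\label{eq:ansatz}
 E_nF\coloneqq(\Phi^nF)_++(\Phi^nF)_-.
\end{equation}

\begin{theorem}\label{thm:main}
Let $0<p\le\infty$ and assume \eqref{eq:hyp}. Then $\mu_p$ is positive and
continuous, and
\begin{equation}\label{eq:main}
 W_n=\mu_p(\chi_n)+o(1).
\end{equation}
If $1<p\le\infty$, then \eqref{eq:mu} has a unique minimizer $F_\chi$ for every
$\chi$ in $\mathcal G$, and
\begin{equation}\label{eq:SW}
 (\capa K)^{-n}P_n\Phi^{-n}-F_{\chi_n}\longrightarrow0
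\end{equation}
locally uniformly in $\Omega$. If $1<p<\infty$, then also
$(\capa K)^{-n}P_n-E_nF_{\chi_n}\to0$ in $L^p(\rho^p\omega)$.
\end{theorem}

For $p=\infty$, earlier results on sets containing arcs require a symmetry or a
single component. Totik and Yuditskii \cite{TY} found the asymptotics of $W_n$ for
real intervals together with smooth curves symmetric about the real line.
Christiansen, Simon, and Zinchenko \cite{CSZ} proved \eqref{eq:SW} for real
intervals with $\rho=1$. Circular arcs and certain polynomial preimages of them
are treated in \cite{TD,CERZ}. The work closest to ours is that of Buchecker,
Eichinger, Rubin, and Wennman \cite{BERW}, who settled the case of one analytic
arc. For one closed curve with corners and cusps, see \cite{MRW}. For $p=2$,
Buchecker \cite{Buchecker} extended Widom's theorem to general measures on one
$C^{1+}$ arc. For other $p$, we refer to \cite{LS} for an interval, to \cite{BEZ}
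for a $C^{1+}$ Jordan region, and to \cite{AZ} for subsets of the line. We know of
no earlier asymptotic formula for $p\ne2,\infty$ on a general analytic arc.

When $p=\infty$, problem \eqref{eq:mu} reduces to a finite-dimensional one. Let
$\mathbf h(x)$ be the vector of harmonic measures of $T_1,\ldots,T_N$ at $x\in D$,
and let $\R_0^N$ consist of the real vectors whose coordinates sum to zero. With
$\partial_{\mathrm n}$ the normal derivative into $D$, set
\[
 \mathrm d\nu_c\coloneqq\frac1{2\pi}\partial_{\mathrm n}(g+c\cdot\mathbf h)\,|\mathrm dw|,
 \qquad \mathcal C\coloneqq\{c\in\R^N_0:\ \nu_c\ge0\}.
\]
Thus $\nu_0=m$, and $\nu_c$ is the equilibrium distribution of a unit charge when
the conductors $K_j$ are held at different potentials. For $c$ in $\mathcal C$, let
$s_c(w)$ be the conditional probability of $w$ given $\psi(w)$ under $\nu_c$, that
is, the share of the charge at $\psi(w)$ that sits on the side $w$. Put
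\[
 H(c)\coloneqq\int_T\log\frac{\rho}{s_c}\dd\nu_c,\qquad
 \Lambda(\tau)\coloneqq\max_{c\in\mathcal C}\big(c\cdot\tau+H(c)\big),\quad\tau\in\R_0^N.
\]

\begin{theorem}\label{thm:entropy}
For every $\chi$ in $\mathcal G$,
\begin{equation}\label{eq:entropy}
 \log\mu_\infty(\chi)=\min\Big\{\Lambda(\tau)+\sum_{i=1}^r g(x_i)\Big\},
\end{equation}
where the minimum is over $0\le r\le N-1$, finite points $x_i$ of $D$, and
$\tau\in\R_0^N$ with $\tau\equiv\chi+\sum_i\mathbf h(x_i)$ modulo $\Z^N$. Moreover,
there is a $c$ in $\mathcal C$ such that $\rho|F_\chi|=\mu_\infty(\chi)s_c$ almost
everywhere on $T$ and the zeros of $F_\chi$ are critical points of
$g+c\cdot\mathbf h$.
\end{theorem}

Widom's conjecture was that $W_n\sim2\mu^*(\chi_n)$, where $\mu^*$ is defined as in
\eqref{eq:mu} but with the norm $\operatorname{ess\,sup}_T\rho|F|$. We have
$\mu_\infty=\mu^*$ for closed curves and $\mu_\infty=2\mu^*$ for real intervals, so
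Theorem~\ref{thm:main} contains both of his formulas. The second part of the next
corollary shows how exceptional the factor $2$ is.

\begin{corollary}\label{cor}
\textup{(a)} If $p=\infty$, then $\liminf W_n\ge e^{H(0)}$. Equality holds if the
numbers $\omega(K_j)$ are linearly independent over $\mathbb Q$.

\textup{(b)} If $p=\infty$ and $W_n/\mu^*(\chi_n)\to2$ along some subsequence, then
$s_c=\frac12$ almost everywhere for some $c$ in $\mathcal C$.

\textup{(c)} If $N=1$ and $0<p\le\infty$, then
\[
 \lim_{n\to\infty}W_n=\exp\int\log\big(\rho\,\gamma_p(s_0\circ w_+)\big)\dd\omega,
 \qquad\gamma_p(s)\coloneqq\inf_{a,b>0}
 \frac{\norm{a+be^{i\vartheta}}_{L^p(\mathrm d\vartheta/2\pi)}}{a^sb^{1-s}}.
\]
\end{corollary}

We now describe the plan of the proof. The guiding idea is taken from the work of
Bondarenko, Ortega-Cerd\`a, and Seip on point evaluation in Paley--Wiener spaces
\cite[Section 2]{BOS}. They write an unknown $L^p$ extremal as an explicit
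oscillating ansatz plus a correction, and they split the change in the $L^p$
functional into a linear term and a convex remainder. In our setting, these are
governed by
\[
 N_p(a)\coloneqq|a|^{p-2}a,\qquad
 B_p(a,h)\coloneqq|a+h|^p-|a|^p-p\re\big(\overline{N_p(a)}\,h\big).
\]
To control the linear term, they expand $N_p$ of the ansatz in a Fourier series in
its phase. Only the first harmonic touches the spectrum of the competing
functions, and the others are harmless. The convex remainder then controls the
correction.

We apply this scheme to the ansatz \eqref{eq:ansatz}, which for $p=2$ goes back to
Widom. The edges of the spectrum are now $\Phi_+^n$ and $\Phi_-^n$, and the phase
is that of $(\Phi_-/\Phi_+)^n$. The outcome is the following substitute for
Pythagoras's theorem.

\begin{lemma}\label{lem:key}
Let $1<p<\infty$, and let $n\to\infty$ through a sequence along which
$\chi_n\to\chi$. Let $Q_n$ be polynomials of degree at most $n$ such that
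$\rho Q_n$ is bounded in $L^p(\omega)$ and $Q_n\Phi^{-n}\to F$ locally uniformly.
Then $F$ is in $\mathcal N(\chi)$, and
\[
 \int|Q_n|^p\rho^p\dd\omega=\norm F_p^p+\int B_p(E_nF,\,Q_n-E_nF)\,\rho^p\dd\omega+o(1).
\]
\end{lemma}

This lemma, proved in Section~\ref{sec:lower}, gives the lower bound in
\eqref{eq:main} for $1<p\le\infty$. For the upper bound we need polynomials close
to $E_nF$. Without smoothness, we cannot rely on Faber polynomials. In
Section~\ref{sec:upper} we use instead a high power of the Cauchy kernel, and we
suppress the rough part of the boundary by an outer function. The analysis of
\eqref{eq:mu} for $p=\infty$ occupies Section~\ref{sec:cheb}.

The letter $C$ denotes positive constants that are independent of $n$ and may
differ between occurrences, and $X\asymp Y$ means $C^{-1}Y\le X\le CY$. We use
standard facts about Hardy spaces on finitely connected domains, for which we
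refer to \cite{Fisher}.

\section{From the ansatz to the lower bound: Proof of Lemma~\ref{lem:key}}
\label{sec:lower}

We begin with some notation. Let $a_j$ be the center of $T_j$. For $\tau$ in
$\R_0^N$, the function
\[
 V_\tau(x)\coloneqq\prod_{j=1}^N(x-a_j)^{\tau_j},\qquad V_\tau(\infty)=1,
\]
has character $\tau$ modulo $\Z^N$ and satisfies $|\log V_\tau|\le C|\tau|$ in the
cut domain. We identify a real function $u$ in $L^1(m)$ with its Poisson integral.
We let $2\pi\tau_j(u)$ be the flux of $u$ out of $T_j$, so that $\tau(u)$ is in
$\R^N_0$. The outer function $[u]\coloneqq e^{u+i\tilde u}$, taken positive at
$\infty$, has character $\tau(u)$.

\subsection{The two sides of $K$}
Near $T$, the function $\lambda=\log\Phi=g+i\theta$ is a conformal coordinate, and
$\mathrm dm=\mathrm d\theta/2\pi$. For points $w,w'$ of $T$, expressions such as
$w+\zeta$ and $w-w'$ will always refer to this coordinate, and
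$\dot\psi\coloneqq\mathrm d\psi/\mathrm d\lambda$. We let the cuts follow lines
$\theta=\text{const}$ near $T$.

We call a compact set $\Gamma\subset T$ \emph{good} if it avoids the cuts and
$\dot\psi(w+\zeta)$ tends to a nonzero limit $\dot\psi(w)$, uniformly for $w$ in
$\Gamma$, when $\zeta\to0$ in any sector $|\arg\zeta|\le\alpha<\pi/2$. The boundary
functions $\psi$ and $\dot\psi$ are continuous on a good set. If $w_n\to w$ in
$\Gamma$ and $r_n\to0^+$, then integration gives
\begin{equation}\label{eq:blowup}
 \frac{\psi(w_n+r_n\zeta)-\psi(w_n)}{r_n}\longrightarrow\dot\psi(w)\zeta
 \quad\text{locally uniformly for }\re\zeta>0.
\end{equation}
By \eqref{eq:hyp} and Egorov's theorem, there is an increasing sequence of good
sets whose union $T_0$ has full measure. Preimages under $\psi$ are henceforth
taken in $T_0$.

\begin{lemma}\label{lem:sides}
The map $\psi$ is at most two-to-one on $T_0$. Let $A$ be the set of $w$ for which
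there is a point $w^*\ne w$ with $\psi(w^*)=\psi(w)$. The involution $w\mapsto w^*$
of $A$ preserves null sets, and in the coordinate $\theta$ it has a negative
approximate derivative almost everywhere.
\end{lemma}

\begin{proof}
Suppose that $\psi(w)=\psi(w^*)$ with $w\neq w^*$. By \eqref{eq:blowup}, Hurwitz's
theorem, and the injectivity of $\psi$ in $D$, the images of the right half-plane
under multiplication by $\dot\psi(w)$ and by $\dot\psi(w^*)$ are disjoint. Hence
$\dot\psi(w)/\dot\psi(w^*)<0$, and there is no room for a third preimage.

Next let distinct points $w',w''$ tend to $w$ in a good set, and put $r=|w'-w''|$.
We use \eqref{eq:blowup} to compare $\psi(w'+r)$ with both $\psi(w')$ and
$\psi(w'')$. This gives
\begin{equation}\label{eq:strict}
 \frac{\psi(w')-\psi(w'')}{w'-w''}\longrightarrow\dot\psi(w).
\end{equation}
So $\psi$ is locally bi-Lipschitz on good sets, and $A$ is a countable union of
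compact sets on which $w\mapsto w^*$ is bi-Lipschitz. By \eqref{eq:strict}, its
derivative along each of these sets is $\dot\psi(w)/\dot\psi(w^*)$.
\end{proof}

We label the preimages $w_\pm$ in any Borel manner. By the definition of $s_0$,
\begin{equation}\label{eq:share}
 \int_Tf\dd m=\int_K\big((s_0f)_++(s_0f)_-\big)\dd\omega .
\end{equation}
Lemma~\ref{lem:sides} shows that $s_0\circ w_\pm>0$ almost everywhere on the set
where $w_\pm$ is defined. Hence $m$ and $\omega$ are equivalent on each of the two
sheets, and $\int s_0^{-1}\dd m\le2$.

\begin{lemma}\label{lem:mu}
The function $\mu_p$ is positive, finite, and continuous. The infimum in
\eqref{eq:mu} is unchanged if we require $F$ to be bounded.
\end{lemma}

\begin{proof}
By subharmonicity, the $L^p$ mean of $a+be^{i\vartheta}$ is a nondecreasing function
of $|a|$ and of $|b|$. Thus $\norm F_p$ increases with $|F|$, and Jensen's
inequality gives
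$\norm F_p\ge\norm{\rho F}_{L^p(m)}\ge|F(\infty)|\exp\int\log\rho\dd\omega$.
Multiplication by $V_\tau$ shows that $\mu_p(\chi+\tau)\le e^{C|\tau|}\mu_p(\chi)$,
and $\mu_p(0)\le\norm1_p<\infty$. For the last assertion, replace $F$ by
$F[u]V_{-\tau(u)}$ with $u=-\log^+(|F|/M)$, and note that $u\to0$ in $L^1(m)$ as
$M\to\infty$.
\end{proof}

\subsection{The harmonics of $N_p(E_nF)$}
Set $U(w)\coloneqq\Phi(w^*)/\Phi(w)$ on $A$. We parametrize each circle by its
polar angle $y$, of which $\theta$ is a smooth function with positive derivative.
By Lemma~\ref{lem:sides}, $\arg U$ has almost everywhere an approximate derivative
$-\alpha(y)<0$. Let $A_R$ be the part of $A$ where $1/R\le\alpha\le R$. The next
lemma says that high powers of $U$ behave like analytic functions that vanish at
$\infty$.

\begin{lemma}\label{lem:U}
Let $\phi$ be a bounded function on $T$ that vanishes outside $A_R$. There is a
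bounded sequence $(Y_n)$ in $H^\infty(D)$ such that $Y_n(\infty)=0$, $Y_n\to0$
locally uniformly in $D$, and $Y_n-\phi U^n\to0$ almost everywhere on $T$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is supported on one circle $T_j$. Choose a Schwartz
function $\eta$ for which $\int\eta(v)e^{-i\alpha v}\dd v$ equals $1$ when
$1/R\le\alpha\le R$ and vanishes unless $1/(2R)\le\alpha\le2R$. On $T_j$, put
\[
 Y_n(y)\coloneqq\int_\R(\phi U^n)(y+v/n)\,\eta(v)\dd v .
\]
This is a polynomial in $(x-a_j)^{-1}$ with no terms of degree less than $n/(2R)$,
and it is bounded on $T_j$ uniformly in $n$. It therefore tends to $0$ locally
uniformly outside $T_j$, in particular on the other circles. For almost every $y$,
\[
 (\phi U^n)(y+v/n)-(\phi U^n)(y)e^{-i\alpha(y)v}\longrightarrow0
\]
locally in measure with respect to $v$, the second term being $0$ if $\phi(y)=0$.
The last assertion follows by dominated convergence.
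\end{proof}

Put $U_n\coloneqq(U\circ w_+)^n$ at two-sided points and $U_n\coloneqq1$ elsewhere.
Then
\[
 E_nF=\Phi_+^n\,(F_++U_nF_-).
\]
Since $\int Y_n\dd m=0$, Lemma~\ref{lem:U} shows that, for each integer $l\neq0$,
$U_n^l\to0$ weak-$*$ on the set of two-sided points. We approximate
$|F_++e^{i\vartheta}F_-|^p$ by its Fej\'er means, which converge uniformly in
$\vartheta$ at each point and are dominated by $(|F_+|+|F_-|)^p$. This yields
\begin{equation}\label{eq:equi}
 \int|E_nF|^p\rho^p\dd\omega\longrightarrow\norm F_p^p
 \qquad\text{if }0<p<\infty\text{ and }\norm F_p<\infty .
\end{equation}

The following observation applies for every $0<p\le\infty$. Suppose that
$\chi_n\to\chi$ and that $\rho Q_n$ is bounded in $L^p(\omega)$, and put
$F_n\coloneqq Q_n\Phi^{-n}$. We may write $[\log\rho]F_n=V_{\tau_n}f_n$, where
$(\tau_n)$ converges and $(f_n)$ is a bounded sequence in $H^p(D)$. Thus $(F_n)$ is
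a normal family. If $F_n\to F$ locally uniformly, then $f_n$ tends to some $f$ in
$H^p(D)$, $F$ is in $\mathcal N(\chi)$, and
\begin{equation}\label{eq:factor}
 \rho F_n=e_nf_n,\qquad\rho F=ef\qquad\text{on }T,
\end{equation}
where $e_n\to e$ uniformly and $|e_n|\asymp1$.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Since $p>1$, $f_n\to f$ weakly in $L^p(m)$. For $l\ge1$ and $\phi$ as in
Lemma~\ref{lem:U},
\[
 \int f_n\phi\,U^{ln}\dd m=\int f_nY_{ln}\dd m+o(1)=f_n(\infty)Y_{ln}(\infty)+o(1)=o(1).
\]
By \eqref{eq:factor}, it follows that $\rho F_n\to\rho F$ weakly on $T$ and that
$\rho F_nU^{ln}\to0$ weakly on $A$.

Set $X_n\coloneqq\rho Q_n\Phi_+^{-n}$, $a\coloneqq\rho F_+$, and
$b\coloneqq\rho F_-$. The polynomial $Q_n$ has the same value on both sides of
$K$, so that at two-sided points
\begin{equation}\label{eq:both}
 X_nU_n^{-l}=\big(\rho F_nU^{-ln}\big)_+=\big(\rho F_nU^{(l-1)n}\big)_- .
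\end{equation}
We use the first expression when $l\le0$ and the second when $l\ge1$. The sequence
$(X_n)$ is bounded in $L^p(\omega)$, and $m$ and $\omega$ are equivalent on each
sheet. Hence, on the two-sided set, $X_nU_n^{-l}$ tends weakly in $L^p(\omega)$ to
$a$ if $l=0$, to $b$ if $l=1$, and to $0$ otherwise. On the one-sided set, $X_n$
tends weakly to $a$. In particular, $a$ and $b$ are in $L^p(\omega)$. The sequence
$a+bU_n$ has the same weak limits, and so
\begin{equation}\label{eq:weak}
 \Delta_nU_n^{-l}\longrightarrow0\ \text{ weakly},\qquad\Delta_n\coloneqq X_n-a-bU_n,
\end{equation}
for every $l$ on the two-sided set and for $l=0$ on the one-sided set.

By the definition of $B_p$,
\[
 \int|Q_n|^p\rho^p\dd\omega=\int|E_nF|^p\rho^p\dd\omega
 +p\re\int\overline{N_p(a+bU_n)}\,\Delta_n\dd\omega
 +\int B_p(E_nF,Q_n-E_nF)\rho^p\dd\omega .
\]
In view of \eqref{eq:equi}, it remains to show that the middle term tends to $0$.
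The Fej\'er means of $\vartheta\mapsto N_p(a+be^{i\vartheta})$ converge uniformly at
each point of $K$ and are bounded by $(|a|+|b|)^{p-1}$. Their maximal error
therefore tends to $0$ in $L^{p/(p-1)}(\omega)$. We may thus replace
$N_p(a+bU_n)$, with an arbitrarily small error that is uniform in $n$, by a finite
sum $\sum_l\beta_lU_n^l$ with $\beta_l$ in $L^{p/(p-1)}(\omega)$. On the one-sided
set, only $\beta_0$ is present. Now \eqref{eq:weak} finishes the proof.
\end{proof}

\subsection{The remaining exponents}
When $p\le1$, we replace convexity by Arestov's device of adding a constant and
averaging logarithms \cite{Arestov}.

\begin{lemma}\label{lem:lower}
Let $0<p\le\infty$, and let $Q_n$ and $F$ be otherwise as in Lemma~\ref{lem:key}.
Then $\norm F_p\le\liminf\norm{\rho Q_n}_{L^p(\omega)}$.
\end{lemma}

\begin{proof}
For $1<p<\infty$, this follows from Lemma~\ref{lem:key} because $B_p\ge0$. For
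$p=\infty$, we apply that case with finite exponents tending to $\infty$.

Let $p\le1$, and put $\ell_\varepsilon(x)\coloneqq\log\max(|x|,\varepsilon)$. If
$(v_n)$ is bounded in $H^p(D)$ and tends to $v$ locally uniformly, then
$\ell_\varepsilon(v_n)$ is bounded in $L^2(m)$. By subharmonicity, the Poisson
integral of any weak limit majorizes $\ell_\varepsilon(v)$ in $D$. Hence every weak
limit is at least $\ell_\varepsilon(v)$ almost everywhere on $T$. We apply this to
$f_n+Y_n$, with $Y_n$ from Lemma~\ref{lem:U}, and to $f_n+c$. In the latter case
the conclusion is pointwise, so it extends from constants $c$ to simple functions
and then, $\ell_\varepsilon$ being Lipschitz, to bounded functions. Since
$\varepsilon$ is arbitrary, \eqref{eq:factor} now gives the following for each
constant $c$. Every weak limit of $\ell_\varepsilon(\rho F_n+c)$ is at least
$\log|\rho F+c|$ on $T$, and every weak limit of $\ell_\varepsilon(\rho F_n+cU^n)$
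is at least $\log|\rho F|$ on $A$.

We keep the notation $X_n,a,b$. By \eqref{eq:both},
$|X_n+c|=|(\rho F_n+cU^n)_-|$ at two-sided points. Both lower bounds therefore
apply to $\ell_\varepsilon(X_n+c)$, and
\[
 \liminf\int\ell_\varepsilon(X_n+c)\dd\omega\ge\int\log\max(|a+c|,|b|)\dd\omega
 =\iint\log|a+be^{i\vartheta}+c|\,\frac{\mathrm d\vartheta}{2\pi}\dd\omega .
\]
We average over $|c|=r$, using Fatou's lemma. The average of
$\ell_\varepsilon(x+c)$ tends to $\log\max(|x|,r)$ uniformly in $x$ when
$\varepsilon\to0$, whence
\[
 \liminf\int\log^+\frac{|X_n|}r\dd\omega\ge
 \iint\log^+\frac{|a+be^{i\vartheta}|}r\,\frac{\mathrm d\vartheta}{2\pi}\dd\omega .
\]
The result follows from the identity $|x|^p=p^2\int_0^\infty r^{p-1}\log^+(|x|/r)\dd r$
and Fatou's lemma.
\end{proof}

\section{A damping argument}\label{sec:upper}

We fix an integer $k\ge3$, on which constants may now depend. We put
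$t\coloneqq k/n$ and take $n$ large. For $w$ in $T$ and $z$ in $K$, set
\[
 \mathcal K_n(w,z)\coloneqq k!\,e^kn\left(\frac{\dot\psi(w+t)}{n(\psi(w+t)-z)}\right)^{k+1},
 \qquad\varkappa(u)\coloneqq\frac{k!}{2\pi}\frac{e^{k+iu}}{(k+iu)^{k+1}} .
\]
By Laplace inversion and Stirling's formula,
\begin{equation}\label{eq:Lk}
 \int_\R\varkappa(u)\dd u=1,\qquad
 L_k\coloneqq\int_\R|\varkappa(u)|\dd u
 =\frac{k!\,e^k}{2\pi k^k}\int_\R\frac{\mathrm dv}{(1+v^2)^{(k+1)/2}}\longrightarrow1
 \quad(k\to\infty).
\end{equation}
The latter limit is what will give us sharp constants. We write
$d(\xi)\coloneqq\dist(\xi,K)$. Koebe's one-quarter theorem and the gradient bound
$|\nabla g|\le2g/d$ show that, for a small fixed $r_0>0$,
\begin{equation}\label{eq:Koebe}
 d(\psi(w+r))\asymp r|\dot\psi(w+r)|,\qquad w\in T,\quad0<r\le2r_0 .
\end{equation}

\subsection{The kernel on a good set}

\begin{lemma}\label{lem:good}
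Let $\Gamma\subset T_0$ be a good set, let $z$ be in $K$, and put
$\Gamma_z\coloneqq\{w\in\Gamma:\psi(w)=z\}$.

\textup{(a)} If $z_n\to z$ in $K$ and $f\ge0$ is continuous on $\Gamma$, then
\[
 \limsup\int_\Gamma f\,|\mathcal K_n(\cdot,z_n)|\dd m\le L_k\sum_{w\in\Gamma_z}f(w).
\]

\textup{(b)} If the points of $\Gamma_z$ are density points of $\Gamma$ and the
functions $f_n$ are uniformly bounded on $T$, then
\[
 \int_\Gamma f_n\Phi^n\mathcal K_n(\cdot,z)\dd m
 =\sum_{w\in\Gamma_z}\Phi(w)^n\int_\R f_n(w+iu/n)\varkappa(u)\dd u+o(1).
\]
\end{lemma}

\begin{proof}
On the part of $\Gamma$ outside any neighborhood of $\Gamma_z$, we have
$\mathcal K_n(\cdot,z_n)=O(n^{-k})$. It is therefore enough to integrate over
$\Gamma\cap I$, where $I$ is a closed arc about a point $w_0$ of $\Gamma_z$, so
short that it avoids the cuts and $\psi$ is bi-Lipschitz on $\Gamma\cap I$. Let
$w_n$ minimize $|\psi-z_n|$ on $\Gamma\cap I$. Then $w_n\to w_0$. For $w=w_n+iu/n$
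in $\Gamma\cap I$,
\[
 n|\psi(w)-z_n|\ge\tfrac n2|\psi(w)-\psi(w_n)|\ge|u|/C .
\]
We also have $n|\psi(w+t)-\psi(w)|\le C$ and, by \eqref{eq:Koebe},
$n|\psi(w+t)-z_n|\ge1/C$. Together these bounds give
\begin{equation}\label{eq:dom}
 |\mathcal K_n(w,z_n)|\dd m(w)\le C(1+|u|)^{-k-1}\dd u .
\end{equation}
Passing to a subsequence, we may assume that $n(z_n-\psi(w_n))/\dot\psi(w_0)$ has
a limit $v$, possibly infinite. If $v$ is finite, then $\re v\le0$; otherwise
\eqref{eq:blowup} and Hurwitz's theorem would place $z_n$ in $\Omega$. By
\eqref{eq:blowup}, for each $u$,
\[
 \frac{\mathcal K_n(w_n+iu/n,z_n)}{2\pi n}\longrightarrow
 \frac{k!\,e^k}{2\pi(k+iu-v)^{k+1}},
\]
where the limit is $0$ if $v=\infty$. The $L^1$ norm of the limit is at most $L_k$,
so (a) follows from \eqref{eq:dom}. In (b) we have $w_n=w_0$, $v=0$, and
$\Phi(w)^n=\Phi(w_0)^ne^{iu}$. The indicator function of $\Gamma$ at $w_0+iu/n$
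tends to $1$ locally in measure, and \eqref{eq:dom} again lets us pass to the limit.
\end{proof}

\subsection{A weight for the rest of the boundary}
Outside the good sets we have no control of the geometry. Integrals of powers of
$d(\xi)/|\xi-z|$ over level curves were used by Andrievskii \cite{Andrievskii}, whose
general estimate loses a factor $\log n$. The next lemma trades this loss for a
weight of bounded mean.

\begin{lemma}\label{lem:weight}
Write $\xi=\psi(w+t)$. There are continuous functions $b_n\ge1$ on $T$ such that
\[
 \int_Tb_n\dd m\le C\qquad\text{and}\qquad
 \sup_{z\in K}\ n\int_T\Big(\frac{d(\xi)}{|\xi-z|}\Big)^4\frac{\mathrm dm}{b_n}\le C .
\]
\end{lemma}

\begin{proof}
Put $g=0$ on $K$ and $\delta_r(z)\coloneqq\dist(z,\{g\ge r\})$. We use Ancona's form
of Hardy's inequality \cite{Ancona}: in a simply connected domain
$G\subsetneq\mathbb C$,
\[
 \int_G\frac{|f|^2}{\dist(\cdot,\partial G)^2}\dd x\dd y\le16\int_G|\nabla f|^2\dd x\dd y,
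 \qquad f\in W^{1,2}_0(G).
\]
For $r\le r_0$, the components of $\{g<r\}$ are Jordan domains. The function
$f=\min(1,2-2g/r)$ has Dirichlet integral $4\pi/r$ over their union, and so
\begin{equation}\label{eq:Hardy}
 \int_{\{g<r/2\}}\delta_r^{-2}\dd x\dd y\le64\pi/r .
\end{equation}

Consider the arc $\{\psi(w+s):r\le s\le2r\}$, with $r\le r_0$. Let $\phi$ be a
$1$-Lipschitz function with $\phi\ge d/3$ on this arc. By \eqref{eq:Koebe}, the
derivative of $\log\phi$ with respect to $s$ is $O(1/s)$, so $\phi$ varies by at
most a constant factor along the arc. This applies to $d$ and to $|\cdot-z|$ for
$z$ in $K$. By Harnack's inequality, it also applies to $\delta_{r'}$ when
$r'\ge4r$. Starting the arc at the point of $\{g=r\}$ nearest to $z$, we get
\begin{equation}\label{eq:doubling}
 \delta_{2r}(z)\le C\delta_r(z),\qquad z\in K,\quad r\le r_0 .
\end{equation}
The arcs with $r=t$ fill the band $\{t\le g\le2t\}$, and the area element,
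integrated along such an arc, is comparable to $n\,d(\xi)^2\dd m$. Put
$t_j\coloneqq2^jt$, and let $J$ be the largest index with $t_J\le r_0$. From these
facts and \eqref{eq:Hardy}, we obtain
\begin{equation}\label{eq:area}
 n\int_{|\xi-z|\le R}d(\xi)^2\dd m\le CR^2\quad(z\in K),\qquad
 \int_T\frac{d(\xi)^2}{\delta_{t_j}(\xi)^2}\dd m\le C2^{-j}\quad(2\le j\le J).
\end{equation}
Hence the function
\[
 b_n(w)\coloneqq1+\sum_{j=2}^J2^{j/2}\frac{d(\xi)^2}{\delta_{t_j}(\xi)^2}
\]
has bounded mean.

Now fix $z$ in $K$. The numbers $\delta_{t_2}(z),\ldots,\delta_{t_J}(z)$ divide the
range of $|\xi-z|$ into $J$ intervals. Let $S_1,\ldots,S_J$ be the corresponding
parts of $T$, in increasing order. On each $S_j$, $|\xi-z|$ varies by at most a
constant factor. For $j<J$ this follows from \eqref{eq:doubling} and the bound
$|\xi-z|\ge\delta_t(z)$, and for $j=J$ from $t_J>r_0/2$. So
$n\int_{S_j}d(\xi)^2|\xi-z|^{-2}\dd m\le C$ by \eqref{eq:area}. On $S_j$ with
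$j\ge2$, we have $\delta_{t_j}(\xi)\le\delta_{t_j}(z)+|\xi-z|\le2|\xi-z|$, and
therefore
\[
 d(\xi)^2|\xi-z|^{-2}\le4\cdot2^{-j/2}b_n .
\]
This holds on $S_1$ as well, since $d(\xi)\le|\xi-z|$. Summation over $j$ completes
the proof.
\end{proof}

\subsection{Polynomials that follow the ansatz}

\begin{lemma}\label{lem:upper}
Let $n\to\infty$ through a sequence along which $\chi_n\to\chi$, and let $F$ be a
bounded function in $\mathcal N(\chi)$. Let $Z\subset K$ be a Borel set with
$\omega(Z)=0$ outside which $F_\pm$ are defined, and let $\varepsilon>0$. Then there
are polynomials $Q_n$ of degree at most $n$ such that
\begin{enumerate}
\item[(i)] $\limsup|(Q_n\Phi^{-n})(\infty)-F(\infty)|\le\varepsilon$;
\item[(ii)] if $z_n\to z$ in $K$, then $\limsup|Q_n(z_n)|$ is at most $\varepsilon$
for $z$ in $Z$, and at most $|F_+(z)|+|F_-(z)|+\varepsilon$ otherwise;
\item[(iii)] $\limsup\int|Q_n-E_nF|\dd\omega\le\varepsilon$.
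\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Lk}, we may fix $k$ so that $2(L_k-1)\sup|F|\le\varepsilon/2$. Let
$\beta>0$ be small. The constants $C$ below do not depend on $\beta$. Choose a good
set $\Gamma\subset T_0\setminus\psi^{-1}(Z)$ with $m(T\setminus\Gamma)\le\beta$, on
which $F(w+r)\to F(w)$ uniformly as $r\to0^+$.

We first construct the damping factor. Let $u_n$ be the bounded harmonic function
in $\{g>t\}$ whose boundary value at $w+t$ is $0$ for $w$ in $\Gamma$ and
$\log(\beta/b_n(w))$ otherwise. Then $u_n\le0$. Since $\log b_n\le b_n^{1/2}$, the
Cauchy--Schwarz inequality gives
\[
 |u_n(\infty)|\le\beta\log\frac1\beta+\Big(\beta\int b_n\dd m\Big)^{1/2}\le C\beta^{1/2}.
\]
By Harnack's inequality, $|\tau(u_n)|\le C\beta^{1/2}$ as well. The function
$O_n\coloneqq[u_n]V_{-\tau(u_n)}$ is single-valued, with
$|O_n|\le\exp(u_n+C\beta^{1/2})$ and $O_n(\infty)=e^{u_n(\infty)}$. Expanding the
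square, we find that
\begin{equation}\label{eq:On}
 \int_T|O_n(w+t)-1|^2\dd m\le e^{2C\beta^{1/2}}-2O_n(\infty)+1\le C\beta^{1/2}.
\end{equation}
Choose $\tau_n\to0$ with $\chi+\tau_n\equiv\chi_n$, and put
$F_n\coloneqq FO_nV_{\tau_n}$. These functions are uniformly bounded, and
$F_n\Phi^n$ is single-valued in $\{g>t\}$.

We next construct $Q_n$. With derivatives taken in the variable $z$ of $\Omega$,
define $G_n$ by
\[
 \Phi^nG_n=\frac{\mathrm d^k}{\mathrm dz^k}\Big\{F_n\Phi^n\Big(\frac{\Phi}{n\Phi'}\Big)^k\Big\}.
\]
Then $G_n$ is analytic in $\{g>t\}$, including $\infty$, except for poles of bounded
order at the finitely many critical points of $g$. By Leibniz's rule and Cauchy's
estimates, $G_n=F_n+O(1/n)$ locally uniformly away from these points; near $\infty$
we use the maximum principle. Let $V=V_\tau$, where $\tau$ represents $\chi_n$ and
is bounded independently of $n$. Let $R_n$ be $V$ times the sum of the principal
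parts of the single-valued function $G_n/V$, in the variable $x$ of $D$. Since
$F_n$ has no poles, the coefficients of these principal parts are $O(1/n)$. Thus
$R_n=O(1/n)$ near $T$, and $R_n(\infty)=0$. The function $\Phi^n(G_n-R_n)$ is
single-valued and analytic in $\{g>t\}$, apart from a pole of order at most $n$ at
$\infty$. We let $Q_n$ be the polynomial part of its Laurent series in $z$. Then
\[
 (Q_n\Phi^{-n})(\infty)=F(\infty)e^{u_n(\infty)}+O(1/n),
\]
which gives (i) when $\beta$ is small.

For $z$ in $K$ and $t<r<r_0$, Cauchy's formula reads
\[
 Q_n(z)=\frac1{2\pi i}\int_{g=r}\frac{\Phi(\xi)^n\big(G_n(\xi)-R_n(\xi)\big)}{\xi-z}\dd\xi .
\]
We integrate by parts $k$ times in the term with $G_n$ and then let $r\to t$. Since
$\Phi/\Phi'=\dot\psi$, this term becomes $\int_Tf_n\Phi^n\mathcal K_n(\cdot,z)\dd m$,
where $f_n(w)\coloneqq F_n(w+t)$. By \eqref{eq:Koebe}, H\"older's inequality, and
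Lemma~\ref{lem:weight}, the term with $R_n$ is bounded by a constant times
\[
 \int_T\frac{d(\xi)}{|\xi-z|}\dd m\le
 \Big(\int_T\frac{d(\xi)^4}{|\xi-z|^4}\frac{\mathrm dm}{b_n}\Big)^{1/4}
 \Big(\int_Tb_n^{1/3}\dd m\Big)^{3/4}\le Cn^{-1/4}.
\]
Outside $\Gamma$, we have $|f_n|\le C\beta/b_n$. Also
$|\mathcal K_n|\le Cn\,d(\xi)^4/|\xi-z|^4$, by \eqref{eq:Koebe} and because $k\ge3$.
Another application of Lemma~\ref{lem:weight} therefore gives
\begin{equation}\label{eq:Qn}
 \sup_{z\in K}\Big|Q_n(z)-\int_\Gamma f_n\Phi^n\mathcal K_n(\cdot,z)\dd m\Big|\le C\beta+o(1).
\end{equation}

On $\Gamma$, the function $|F|$ is continuous and
$|f_n|\le e^{C\beta^{1/2}}|F|+o(1)$ uniformly. Since $\Gamma_z$ is empty for $z$ in
$Z$, (ii) follows for small $\beta$ from \eqref{eq:Qn}, Lemma~\ref{lem:good}(a), and
our choice of $k$. To prove (iii), set
\[
 y_n(w)\coloneqq\mathbf 1_\Gamma(w)\int_\R f_n(w+iu/n)\varkappa(u)\dd u-F(w).
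\]
Then $|y_n|\le C$, and $\limsup\int|y_n|\dd m\le C\beta^{1/4}$ by \eqref{eq:Lk} and
\eqref{eq:On}. By (ii), the $Q_n$ are uniformly bounded on $K$.
Lemma~\ref{lem:good}(b) applies for $\omega$-almost every $z$, so \eqref{eq:Qn} and
\eqref{eq:share} give
\[
 \limsup\int|Q_n-E_nF|\dd\omega\le C\beta+\limsup\int_T\frac{|y_n|}{s_0}\dd m .
\]
The right-hand side tends to $0$ with $\beta$ because $1/s_0$ is integrable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $n\to\infty$ through any sequence along which $\chi_n$ converges, say to $\chi$.
Every element of the compact group $\mathcal G$ arises in this way. We first show
that
\begin{equation}\label{eq:limsup}
 \limsup W_n\le\mu_p(\chi).
\end{equation}
Let $F$ be a bounded function in $\mathcal N(\chi)$ with $F(\infty)=1$, and take
$Q_n$ from Lemma~\ref{lem:upper}. If $p=\infty$, we choose $Z$ so that
$\rho(|F_+|+|F_-|)\le\norm F_\infty$ outside $Z$. By (ii), the compactness of $K$,
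and the upper semicontinuity of $\rho$,
\[
 \limsup\norm{Q_n}\le\norm F_\infty+\varepsilon\sup\rho .
\]
If $p<\infty$, we choose $Z$ so that it carries $\sigma_s$. By (ii), the $Q_n$ are
eventually bounded by $2\sup|F|+2\varepsilon$, and
$\limsup\int|Q_n|^p\dd\sigma_s\le\varepsilon^p\sigma_s(K)$. Along with (iii) and
\eqref{eq:equi}, this shows that $\limsup\norm{Q_n}$ exceeds $\norm F_p$ by at most
a quantity that tends to $0$ with $\varepsilon$. In either case, the leading
coefficient of $Q_n$ is $(\capa K)^{-n}(Q_n\Phi^{-n})(\infty)$. Hence (i) and
Lemma~\ref{lem:mu} give \eqref{eq:limsup}.

Now put $Q_n\coloneqq(\capa K)^{-n}P_n$. By \eqref{eq:limsup}, $\rho Q_n$ is bounded
in $L^p(\omega)$, so the functions $Q_n\Phi^{-n}$ form a normal family. If $F$ is
their limit along a subsequence, then $F$ is in $\mathcal N(\chi)$ and
$F(\infty)=1$. Along this subsequence, Lemma~\ref{lem:lower} gives
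\[
 \mu_p(\chi)\le\norm F_p\le\liminf W_n .
\]
So $W_n\to\mu_p(\chi)$, and every such $F$ is a minimizer. Since $\mu_p$ is
continuous and $\mathcal G$ is compact, we have proved \eqref{eq:main}.

The minimizer is unique for $1<p<\infty$ by strict convexity, and for $p=\infty$ by
Lemma~\ref{lem:unique} below. Thus $Q_n\Phi^{-n}\to F_\chi$ whenever $n\to\infty$
and $\chi_n\to\chi$. By a diagonal argument, $F_\chi$ then depends continuously on
$\chi\in\mathcal G$ with respect to locally uniform convergence, and \eqref{eq:SW}
follows.

Finally, let $1<p<\infty$ and $\chi_n\to\chi$. Lemma~\ref{lem:key} and
\eqref{eq:limsup} imply that
\[
 \int B_p(E_nF_\chi,Q_n-E_nF_\chi)\rho^p\dd\omega\longrightarrow0 .
\]
Taylor's formula gives $|h|^2(|a|+|h|)^{p-2}\le CB_p(a,h)$. Hence
$Q_n-E_nF_\chi\to0$ in $L^p(\rho^p\omega)$, directly if $p\ge2$ and by H\"older's
inequality if $p<2$. For suitable $\tau_n\to0$, the functions $V_{\tau_n}F_{\chi_n}$
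form a minimizing sequence for $\mu_p(\chi)$. By uniform convexity,
$\norm{F_{\chi_n}-F_\chi}_p\to0$, so we may replace $E_nF_\chi$ by $E_nF_{\chi_n}$.
\qed

\section{The Chebyshev case}\label{sec:cheb}

By Green's identity,
\begin{equation}\label{eq:Green}
 \int_Tu\dd\nu_c=u(\infty)+c\cdot\tau(u),\qquad u\in L^1(m).
\end{equation}
The measure $\nu_c$ is the restriction to $T$ of the differential
$(\pi i)^{-1}\partial(g+c\cdot\mathbf h)$. This differential extends by reflection
to the Schottky double of $D$, which has genus $N-1$, and it has two simple poles
there. So it has $2N-2$ zeros, of which at most $N-1$ are in $D$. For $c$ in
$\mathcal C$, it follows that $\mathrm d\nu_c/\mathrm dm$ is bounded and has an
integrable logarithm. Since $s_0\,\mathrm d\nu_c/\mathrm dm\le Cs_c$, the function
$\log s_c$ is in $L^1(m)$.

\begin{lemma}\label{lem:unique}
Let $G$ be a minimizer for $\mu\coloneqq\mu_\infty(\chi)$. There is a $c$ in
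$\mathcal C$ such that $\rho|G|=\mu s_c$ almost everywhere and each zero of $G$ is a
zero of $\partial(g+c\cdot\mathbf h)$ of at least the same order. There is no other
minimizer.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the space of single-valued meromorphic functions $q$ in $D$ that
have bounded boundary values and for which $qG$ is in $\mathcal N(\chi)$. In the
real space $L^\infty(m)$, consider the subspace and the open convex set
\begin{align*}
 \mathcal L&\coloneqq\{\re q+u:\ q\in\mathcal Q,\ u\in L^\infty(m),\ \tau(u)=0,\
 \re q(\infty)+u(\infty)=0\},\\
 \mathcal O&\coloneqq\{y:\ \norm{e^yG}_\infty<\mu\}.
\end{align*}
They are disjoint. Indeed, suppose that $y=\re q+u$ lies in both. By convexity,
$\norm{e^{\varepsilon y}G}_\infty\le\mu-\varepsilon/C$ for $0<\varepsilon<1$. The
function $(1+\varepsilon q)[\varepsilon u]G$ is in $\mathcal N(\chi)$. Its modulus is
$e^{\varepsilon y+O(\varepsilon^2)}|G|$ on $T$ and $1+O(\varepsilon^2)$ at $\infty$,
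contrary to the minimality of $G$.

By the Hahn--Banach theorem, some linear functional vanishes on $\mathcal L$ and is
negative on $\mathcal O$. It vanishes whenever $u(\infty)=0$ and $\tau(u)=0$, so it
is a linear combination of these finitely many functionals. The set $\mathcal O$
contains every $y$ with negative essential supremum. By \eqref{eq:Green}, our
functional is therefore a positive multiple of $\nu_c$ for some $c$ in $\mathcal C$.
Thus
\begin{equation}\label{eq:multiplier}
 \int q\dd\nu_c=q(\infty)\quad(q\in\mathcal Q),\qquad
 \int y\dd\nu_c\le0\quad\text{if }y\in L^\infty(m),\ \norm{e^yG}_\infty\le\mu .
\end{equation}
We apply the first relation to rational functions $q$ with poles at zeros of $G$.
The residue theorem then gives the assertion about the zeros.

Put $v\coloneqq\rho|G|/\mu$, so that $v_++v_-\le1$. Let $y=\log(s_c/v)$ on those
fibers of $\psi$ on which this function is bounded in modulus by $M$, and let $y=0$
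elsewhere. Then $\norm{e^yG}_\infty\le\mu$, so $\int y\dd\nu_c\le0$. But the sum of
$s_c\log(s_c/v)$ over a fiber is positive unless $v=s_c$ on that fiber. Letting
$M\to\infty$, we conclude that $v=s_c$ almost everywhere.

Now let $F$ and $F'$ be two minimizers. We apply what we have proved to
$G\coloneqq(F+F')/2$ and put $q\coloneqq(F-F')/(2G)$. All three minimizers satisfy
$\rho(|F_+|+|F_-|)=\mu$. Hence $|F|+|F'|=2|G|$ on $T$, which means that
$-1\le q\le1$ there. It follows that $|F|=(1+q)|G|$, and so $qs_c$ sums to zero over
almost every fiber. In particular, the real measure $q\nu_c$ has mass zero on each
$T_j$. For $f$ in $H^\infty(D)$, the function $qf$ is in $\mathcal Q$ and vanishes at
$\infty$. By \eqref{eq:multiplier}, $q\nu_c$ thus annihilates every smooth real $u$
with $\tau(u)=0$. Therefore $q\nu_c=\nu_{c'}-\nu_0$ for some $c'$ in $\R^N_0$, and
\[
 0=\int_T(c'\cdot\mathbf h)\,q\dd\nu_c=-\frac1{2\pi}\int_D|\nabla(c'\cdot\mathbf h)|^2\dd x\dd y .
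\]
So $c'=0$, $q=0$, and $F=F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
By Lemma~\ref{lem:unique}, only \eqref{eq:entropy} remains to be proved. For $c$ in
$\mathcal C$ and real $u$ in $L^1(m)$, Jensen's inequality gives
\begin{equation}\label{eq:Gibbs}
 \int u\dd\nu_c+H(c)\le\log\int\frac{\rho e^u}{s_c}\dd\nu_c\le\log\norm{e^u}_\infty,
\end{equation}
with equality for $u=\log(s_c/\rho)$. The function
\[
 \widetilde\Lambda(\tau)\coloneqq\inf\big\{\log\norm{e^u}_\infty-u(\infty):\
 u\in L^1(m),\ \tau(u)=\tau\big\}
\]
is finite and convex on $\R_0^N$. By \eqref{eq:Green}, its Legendre transform at $c$
is the supremum of $\int u\dd\nu_c-\log\norm{e^u}_\infty$ over all $u$. For $c$ in
$\mathcal C$, this equals $-H(c)$ by \eqref{eq:Gibbs}. For other $c$ it is $+\infty$,
as we see by taking $u$ very negative where $\nu_c$ is negative. Convex duality now
shows that $\widetilde\Lambda=\Lambda$.

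Let $g(\cdot,x)$ be the Green function with pole at $x$. Given $x_i$ and $\tau$ as in
the theorem and $u$ with $\tau(u)=\tau$, there is an $F$ in $\mathcal N(\chi)$ with
$\log|F|=u-\sum_ig(\cdot,x_i)$. It satisfies
\[
 \log\frac{\norm F_\infty}{|F(\infty)|}=\log\norm{e^u}_\infty-u(\infty)+\sum_ig(x_i),
\]
and so $\log\mu_\infty(\chi)\le\Lambda(\tau)+\sum_ig(x_i)$.

Conversely, $F_\chi$ has at most $N-1$ zeros $x_i$. We may write
$\log|F_\chi|=u-v-\sum_ig(\cdot,x_i)$, where $u$ is the Poisson integral of
$\log|F_\chi|$ and $v$ is that of a nonnegative measure. The vector
$\tau\coloneqq\tau(u-v)$ satisfies the required congruence, and
$u(\infty)-v(\infty)=\sum_ig(x_i)$. Formula \eqref{eq:Green}, extended to measures,
shows that $v(\infty)+c\cdot\tau(v)\ge0$ for $c$ in $\mathcal C$. Hence
\eqref{eq:Gibbs} gives
$\log\mu_\infty(\chi)\ge\sum_ig(x_i)+c\cdot\tau+H(c)$ for every such $c$.
\end{proof}

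\begin{proof}[Proof of Corollary~\ref{cor}]
Inequality \eqref{eq:Gibbs} with $c=0$ shows that $\mu_\infty\ge e^{H(0)}$, with
equality at the character of $[\log(s_0/\rho)]$. Under the independence assumption,
$\mathcal G$ contains every character by Kronecker's theorem. This proves (a).

In (b), we get a $\chi$ in $\mathcal G$ with $\mu_\infty(\chi)=2\mu^*(\chi)$, since
$\mu^*$ is continuous for the same reason as $\mu_p$. By a normal family argument,
$\mu^*(\chi)$ is attained by some $F$. Then $\norm F_\infty\le2\mu^*(\chi)$, so
$F=F_\chi$, and $s_c=\rho|F|/\mu_\infty(\chi)\le\frac12$. As $s_c$ sums to $1$ over
each fiber, $s_c=\frac12$.

To prove (c), write $\gamma\coloneqq\gamma_p(s_0\circ w_+)$. Jensen's inequality and
\eqref{eq:share} give
\[
 \log\norm F_p\ge\int\log(\rho\gamma)\dd\omega+\int\log|F|\dd m
 \ge\int\log(\rho\gamma)\dd\omega+\log|F(\infty)| .
\]
For the converse, define a positive function $v$ on $T$ as follows. At two-sided
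points, $v_+/v_-$ is the optimal ratio $a/b$ within $[1/M,M]$ in the definition of
$\gamma$. At all points, $v_++v_-e^{i\vartheta}$ has $L^p$ mean $1$. Then $\log v$ is
bounded, and $F=[\log(v/\rho)]$ satisfies $\norm F_p=1$. As $M\to\infty$,
$-\log F(\infty)$ decreases to $\int\log(\rho\gamma)\dd\omega$. Thus
$\log\mu_p(0)=\int\log(\rho\gamma)\dd\omega$, and (c) follows from \eqref{eq:main}.
\end{proof}

\end{document}
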